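\documentclass[12pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\EF}{\textnormal{EF}}
\newcommand{\REF}{\textnormal{REF}}
\newcommand{\CREF}{\textnormal{CREF}}
\newcommand{\ANS}{\textnormal{ANS}}
\newcommand{\MAT}{\textnormal{MAT}}
\newcommand{\WR}{\textnormal{WRank}}
\newcommand{\PS}{\textnormal{PS}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\K}{\mathbb{K}}
\newcommand{\bits}{\{0,1\}}

\title{NP-hardness of Automating Extended Frege and Failure of Feasible
Disjunction under a Pseudo-Surjectivity Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Extended Frege (EF) is NP-hard to automate and lacks the weak
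feasible disjunction property, unless it has subexponential proofs that some
polynomials of constant degree need large arithmetic circuits. The precise
hypothesis is that the map from circuits to coefficient lists is
pseudo-surjective for EF. The same holds for every extension of EF by a
polynomial-time set of axioms. Both results come from an unconditional reduction,
which turns a proof of a sufficiently large polynomial EF lower bound, for any
unsatisfiable formula, into a proof that hard polynomials exist. For Frege systems
we derive weaker conclusions from the hardness of the weak rank principle.
\end{abstract}

\section{Introduction}

Suppose that CNFs $A$ and $B$ have no variable in common and that $A\land B$ has a
short refutation. The \emph{weak feasible disjunction property} of a proof system
\cite{Pud03} asks that one of $A$, $B$ then have a refutation at most polynomially
longer. Pudl\'ak \cite{Pud03} argued that only very weak systems should have this
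property. His argument concerns \emph{refutation statements}, which express that a
given CNF has a refutation of a given size. Refuting such a statement means proving
a lower bound. Atserias and M\"uller \cite{AM} showed that resolution cannot do this
efficiently for resolution refutations of any unsatisfiable CNF. Garl\'{\i}k
\cite{Gar} extended their lower bound to $\textnormal{Res}(k)$ and deduced that the
property fails there for $k\ge2$.

We ask the same questions about Extended Frege, and about all \emph{strong} proof
systems, that is, extensions of $\EF$ by a polynomial-time set of axioms. Here an
assumption is unavoidable at present. A polynomially bounded system has the weak
feasible disjunction property, and no strong system is known not to be polynomially
bounded.

Our assumption comes from the theory of proof complexity generators. By counting,
most forms of a large constant degree in $N$ variables have no arithmetic circuit of
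size $N^c$. Let a student name forms one after another, and let a teacher try to
answer each with a circuit of that size. The student may use the earlier answers
when choosing the next form. The hypothesis $\PS_\Z$ for a system $P$ says that there
is no student for which $P$ proves, in subexponential size, that the teacher has to
fail. Here the circuits are over $\Z$. A variant $\PS_{\F}$ uses circuits over $\F$
and polylogarithmic degree; see Definition~\ref{def:ps}. This is Kraj\'{\i}\v{c}ek's
notion of exponential pseudo-surjectivity \cite{Kra04}, with two changes that
strengthen the assumption: the circuits are arithmetic rather than Boolean, and the
student may use more than one input length. The formulas for a single round are
those of \cite{ST,GGLST}, up to encoding. The hypothesis concerns one proof system,
and it is not known to imply $\textnormal{P}\ne\textnormal{NP}$.

\begin{theorem}\label{thm:fdp}
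A strong proof system $P$ that satisfies $\PS_\Z$ or $\PS_{\F}$ does not have the
weak feasible disjunction property. More precisely, there are $\varepsilon>0$ and
unsatisfiable CNFs $A_m$, $B_m$ in disjoint sets of variables such that for all
large $m$:
\begin{enumerate}[(i)]
\item every $P$ refutation of $A_m$ has size greater than $2^{m^\varepsilon}$;
\item every $P$ refutation of $B_m$ has size greater than $2^{m}$;
\item $A_m\land B_m$ has an $\EF$ refutation of size $m^{O(1)}$ under $\PS_\Z$, and
of size $2^{(\log m)^{O(1)}}$ under $\PS_{\F}$.
\end{enumerate}
\end{theorem}

An argument of Rudich \cite{Rud} rules out the property for systems that \emph{do}
prove Boolean circuit lower bounds, assuming that there are no nondeterministic
natural proofs. Kraj\'{\i}\v{c}ek \cite{Kra26} ruled out the version with many
disjuncts for all systems above a certain extension of $\EF$, assuming demi-bits
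and a circuit lower bound for E. Khaniki \cite{Kha} obtained related conditional
results from implicit proofs based on interactive protocols.

Our principal result concerns proof search. A system is \emph{automatable in time
$T$} if some algorithm, given an unsatisfiable CNF $F$, finds a refutation within
$T(|F|+s)$ steps, where $s$ is the least size of a refutation of $F$. Automating
is NP-hard for resolution \cite{AM}, for $\textnormal{Res}(k)$ \cite{Gar}, and for
depth-$d$ Frege on formulas of depth growing with $d$ \cite{Pap}. Under a hypothesis
about the weak pigeonhole principle, automating constant-depth Frege on CNFs would
put CNF satisfiability in time $2^{o(n)}$ \cite{WPHP}. For $\EF$ and Frege,
non-automatability follows from cryptographic assumptions \cite{KP,BPR}, but those
arguments do not give NP-hardness. Resolution refutation statements cannot give it
either, since these systems prove resolution lower bounds \cite{PAP,PAP2}.

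Write QP and SUBEXP for time $2^{(\log n)^{O(1)}}$ and $2^{n^{o(1)}}$. Time bounds
are taken to be non-decreasing and time-constructible.

\begin{theorem}\label{thm:aut}
Let $P$ be a strong proof system, and let $Q$ be any proof system that simulates
$\EF$ and is simulated by $P$; for instance, $P=Q=\EF$. If $P$ satisfies $\PS_\Z$,
then the following hold.
\begin{enumerate}[1.]
\item If $Q$ is automatable in polynomial time, then $\textnormal{P}=\textnormal{NP}$.
\item If $Q$ is automatable in quasi-polynomial time, then
$\textnormal{NP}\subseteq\textnormal{QP}$.
\item If $Q$ is automatable in subexponential time, then
$\textnormal{NP}\subseteq\textnormal{SUBEXP}$.
\end{enumerate}
Item 2 also holds if $P$ satisfies $\PS_{\F}$.
\end{theorem}

Both theorems rest on Theorem~\ref{thm:lb}, which says that under either hypothesis
the $\EF$ refutation statement of \emph{every} unsatisfiable CNF is hard for $P$.
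That in turn follows from an unconditional reduction, Theorem~\ref{thm:red}. Pich and
Santhanam \cite{PS} gave evidence that lower bounds are hard to prove for random
formulas. The closest earlier reduction is due to Santhanam and Tzameter \cite{ST}.
They formalize the theorem of Grochow and Pitassi \cite{GP} that lower bounds for
the Ideal Proof System imply $\textnormal{VP}\ne\textnormal{VNP}$. A refutation in
that system is a polynomial identity of high degree, which $\EF$ is not known to be
able to verify. Our reduction uses only identities that can be checked by expanding
both sides.

The idea is to compress the complete search tree of a CNF, from the leaves to the
root. Each node receives a short label, and each level receives a small circuit
that tests labels. The label of a node is an arithmetic circuit whose coefficients
list the two computations that accept the labels of its children. By itself this
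saves nothing, because the test would at least double in size at each level.
However, the coefficients of a circuit of low degree depend on its constants with
low degree, as Raz observed \cite{Raz}. So the new test is the vanishing of one
polynomial of low degree. The teacher supplies a small circuit for that polynomial
too, and the test returns to its original size.

Compression along a tree is a standard use of the dual weak pigeonhole principle
\cite{Jer,Kra04}, and the repeated halving resembles the batch arguments of
\cite{CJJ}. Guessed circuits for low-degree polynomials were used to speed up
nondeterministic algorithms in \cite{BGKMS,CGGM}, and instance compression is turned
into certificates of unsatisfiability in \cite{Ker}.

For Frege systems a single sequence of formulas suffices as the hypothesis. The
\emph{weak rank principle} $\WR_m$ (see \cite{GGRT}) is the unsatisfiable statement
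that over $\F$ the identity matrix of order $m^2$ is the product of an $m^2\times m$
matrix and an $m\times m^2$ matrix. It has quasi-polynomial Frege refutations
\cite{HT}. Its superpolynomial hardness is a strengthening of the conjecture that
$AB=I\to BA=I$ is hard for Frege \cite{SC}.

\begin{theorem}\label{thm:frege}
Suppose that Frege refutations of $\WR_m$ require size $m^{\omega(1)}$.
\begin{enumerate}[1.]
\item If Frege is automatable in polynomial time, then for every $\varepsilon>0$
there is $\delta>0$ such that satisfiability of circuits with $n$ inputs and size
$2^{\delta n}$ is decidable in time $O(2^{\varepsilon n})$.
\item If Frege has the weak feasible disjunction property, then all unsatisfiable
3-CNFs in $n$ variables have Frege refutations of size $2^{o(n)}$.
\end{enumerate}
\end{theorem}

\section{Preliminaries}

We write $[s]=\{1,\dots,s\}$, and logarithms are to base 2. A \emph{form} is a
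homogeneous polynomial. A refutation of a CNF $F$ is a proof of $\neg F$. Sizes are
measured in bits, and a refutation is at least as long as the formula it refutes.
A system $P$ \emph{simulates} $Q$ if shortest $P$ proofs are at most polynomially
longer than shortest $Q$ proofs. A proof system is \emph{strong} if it is $\EF$
together with all substitution instances of a polynomial-time set of tautologies.

Boolean circuits consist of binary NAND gates. The \emph{CNF of} a circuit has a
variable for each input and each gate. It states that every gate is evaluated
correctly and that the output is 1. A statement about circuits is expressed by a
formula that has the gate definitions as antecedents. For $t\ge|F|$, let $\REF^F_t$
be the CNF, in fresh variables, of the usual circuit that checks whether a string of
$t$ bits is a (padded) $\EF$ refutation of $F$. It is computable in time $t^{O(1)}$
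and has size at least $t$.

We use three standard facts about $\EF$ and the theory $S^1_2$
\cite{Cook,Buss}; see \cite[Chapter 9]{Kra95}. The theory has symbols for
polynomial-time algorithms. It proves induction for polynomial-time predicates.

\begin{enumerate}[(F1)]
\item\label{f:trans} If $R$ is a polynomial-time predicate and $S^1_2$ proves
$\forall x\,R(x)$, then the propositional translations of $R$ for inputs of length
$N$ have $\EF$ proofs of size $N^{O(1)}$. This remains true when some input bits are
replaced by constants.
\item\label{f:refl} The reflection principle: $F\land\REF^F_t$ has an $\EF$
refutation of size $t^{O(1)}$.
\item\label{f:restr} Let $F$ and $H$ share no variables. From an $\EF$ refutation of
$F\land H$ and a satisfying assignment of $H$, one computes in polynomial time an
$\EF$ refutation of $F$, by substituting the assignment and evaluating $H$. This is
provable in $S^1_2$.
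\end{enumerate}

We say that a CNF $G$ \emph{reduces to} a CNF $H$ \emph{in size $R$} if, for some
circuit $\Phi$, there is an $\EF$ proof of size at most $R$ of the statement `if $y$
satisfies $G$, then $\Phi(y)$ satisfies $H$'.

\begin{lemma}\label{lem:red}
Let $P$ be strong. If $G$ reduces to $H$ in size $R$ and $H$ has a $P$ refutation of
size $S$, then $G$ has a $P$ refutation of size $(R+S)^{O(1)}$.
\end{lemma}

\begin{proof}
Introduce the gates of $\Phi$ by the extension rule. Repeat the refutation of $H$
with the outputs of $\Phi$ as its variables and with fresh extension variables.
Additional axioms remain axioms under this renaming. The proof given by the
reduction now yields $\neg G$.
\end{proof}

\section{Universal Circuits and Pseudo-Surjectivity}

Let $\K$ be $\Z$ or $\F$, and let $c\ge1$ be an integer. We describe arithmetic
circuits by the constants of a universal circuit, as in \cite{Raz}.

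\begin{definition}
Let $N\ge2$ and $d\ge1$, and put $s=N^c$. For $i\in[s]$ and $2\le h\le d$ define
\[
 f_{1,i}=\sum_{v\in[N]}u_{i,v}X_v,\qquad
 f_{h,i}=\sum_{g\in[h-1]}\ \sum_{a,b\in[s]}u_{h,i,g,a,b}\,f_{g,a}\,f_{h-g,b}.
\]
Let $U_{N,d}(u;X)=f_{d,1}$. The $u$-variables are called \emph{parameters}. A
\emph{seed for $(N,d)$} assigns to each parameter an integer in $[-2^s,2^s)$. These
integers are written in two's complement, so every bit string of the right length
is a seed.
\end{definition}

Over $\F$ only the parities of the entries of a seed matter.

\begin{lemma}\label{lem:univ}
The polynomial $U_{N,d}$ has at most $d^2s^3$ parameters and is computed by
$O(d^2s^3)$ ring operations. It is a form of degree $d$ in $X$, and its coefficients
are polynomials of degree at most $2d-1$ in the parameters. At any seed, their
absolute values sum to at most $(ds^22^s)^{2d-1}$.
\end{lemma}

\begin{proof}
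There are $sN+s^3d(d-1)/2$ parameters, and each accounts for $O(1)$ operations. The
other claims hold for $f_{h,i}$ with $2h-1$ in place of $2d-1$. This follows by
induction on $h$ from $1+(2g-1)+(2(h-g)-1)=2h-1$.
\end{proof}

\begin{definition}
An \emph{$m$-student of degree $D$} is a finite sequence
$\Sigma=(N_i,d_i,B_i)_{i\in[q]}$, where $N_i\ge m$, $d_i\le D$, and $B_i$ is a
Boolean circuit. The inputs of $B_i$ are seeds $y_j$ for $(N_j,d_j)$, $j<i$. Its
output is the full coefficient list of a form of degree $d_i$ in $N_i$ variables
with coefficients in $\bits$, called the $i$th \emph{query}. The \emph{answer}
$y_i$ is \emph{correct} if
\[
 U_{N_i,d_i}(y_i;X)=B_i(y_1,\dots,y_{i-1})\quad\text{in }\K[X].
\]
We let $\ANS_\Sigma$ be the CNF of the circuit that checks, by expanding the
left-hand sides, that all of $y_1,\dots,y_q$ are correct.
\end{definition}

If $q=1$, a refutation of $\ANS_\Sigma$ proves a circuit lower bound for one fixed
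form. In general it proves that one of the queries is a hard form.

\begin{definition}\label{def:ps}
A proof system $P$ \emph{satisfies $\PS_\Z$} if, for $\K=\Z$ and some $c$, the
following holds. For every constant $D$ there is $\varepsilon>0$ such that for all
large $m$ and all $m$-students $\Sigma$ of degree $D$, the CNF $\ANS_\Sigma$ has no
$P$ refutation of size at most $2^{m^\varepsilon}$.

It \emph{satisfies $\PS_{\F}$} if, for $\K=\F$, some $c$ and some $\varepsilon>0$,
the same conclusion holds for all large $m$ and all $m$-students of degree
$\log^2m$.
\end{definition}

Our students use only two pairs $(N_i,d_i)$. Over $\Z$ they have degree $160c^2$.

\section{Compressed Refutations}\label{sec:cref}

Fix $\K$ and $c$. In Sections~\ref{sec:cref}--\ref{sec:proofs}, implicit constants
may depend on $c$ and on the proof systems, and $m$ is sufficiently large. Put
\[
 e=20c^2,\qquad \ell=m^{19c^2},\qquad M=m^{4c}.
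\]
A \emph{label} is a seed for $(m,e)$. It consists of $O(m^{3c})$ integers and has
$\lambda=O(m^{4c})$ bits, so $\lambda<\ell$. The form $U_{m,e}(u;X)$ has at least
$(m/e)^e\ge2\ell$ coefficients. Let $G^0(u)$ be the vector of its first $\ell$
coefficients, and let $G^1(u)$ be the vector of the next $\ell$.

We choose an integer $k$ and a univariate integer polynomial $\psi$ as follows.
\begin{itemize}
\item If $\K=\Z$, let $k=m^{c+1}$ and $\psi(v)=v^2$.
\item If $\K=\F$, let $k$ be the least power of two with $2^k>2\ell$. Let $\psi$ be
the $(\log k)$-fold iterate of $3v^2-2v^3$, a modulus-amplifying polynomial
\cite{Yao}.
\end{itemize}
Finally, put
\[
 d=4e\deg\psi,\qquad L=M^d.
\]
Over $\Z$ we have $d=160c^2$ and $L=m^{O(1)}$. Over $\F$ we have $k=O(\log m)$ and
$\deg\psi=k^{\log3}$, so $d\le\log^2m$ and $L=2^{O(\log^3m)}$.

\begin{definition}
For $0\le j\le m$, a \emph{$j$-test} is a Boolean circuit $T(x,u)$ whose inputs are
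bits $x_1,\dots,x_j$ and the $\lambda$ bits of a label $u$. Besides $x_1,\dots,x_j$
it has exactly $\ell$ nodes $z_1,\dots,z_\ell$, in topological order. The first
$\lambda$ of them are the bits of $u$, and $z_\ell$ is the output. The
\emph{computation} of $T$ on an input is the vector of values of these $\ell$ nodes.

The \emph{constraints} of $T$ are the polynomial $z_\ell-1$ and, for each gate $z_g$
with predecessors $v$ and $v'$, the polynomial $z_g+vv'-1$. For $j\ge1$ define the
integer polynomial
\begin{equation}\label{eq:Q}
 Q_T(x_1,\dots,x_{j-1},u)=\sum_{b\in\bits}\ \sum_{E}
 \psi\bigl(E(x_1,\dots,x_{j-1},b,G^b(u))\bigr),
\end{equation}
where $E$ ranges over the constraints of $T$ and $u$ stands for the parameters of
$U_{m,e}$.
\end{definition}

The sum \eqref{eq:Q} has at most $2\ell$ terms. For a label $u$ and $b\in\bits$, let
$u^{[b]}$ be the label whose bits are the parities of the first $\lambda$ entries of
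$G^b(u)$.

\begin{lemma}\label{lem:Q}
Let $T$ be a $j$-test with $j\ge1$, let $a\in\bits^{j-1}$, and let $u$ be a label.
\begin{enumerate}[(a)]
\item If $Q_T(a,u)\equiv0\pmod{2^k}$, then $T(ab,u^{[b]})=1$ for both $b\in\bits$.
\item Suppose that for both $b$ there is a label $u_b$ such that $T(ab,u_b)=1$ and
$G^b(u)$ equals, in $\K$, the computation of $T$ on $(ab,u_b)$. Then
$Q_T(a,u)\equiv0\pmod{2^k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call the integers $E(a,b,G^b(u))$ the \emph{errors}. We claim that $2^k$ divides
$Q_T(a,u)$ if and only if all errors are zero in $\K$.

Let $\K=\Z$. By Lemma~\ref{lem:univ}, each error has absolute value at most
$2^{O(m^c)}$. So $Q_T(a,u)$ is a sum of squares that lies in $[0,2^k)$, and the claim
follows.

Let $\K=\F$. We have $3v^2-2v^3=v^2(3-2v)$ and $1-(3v^2-2v^3)=(1-v)^2(1+2v)$. Hence,
for $\beta\in\bits$, if $v\equiv\beta\pmod{2^i}$ then
$3v^2-2v^3\equiv\beta\pmod{2^{2i}}$. It follows that $\psi(v)$ is congruent modulo
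$2^k$ to the parity of $v$. So $Q_T(a,u)$ is congruent to the number of odd errors,
which is at most $2\ell<2^k$. This proves the claim.

An accepting computation is a zero of all constraints, which gives (b). In (a), all
errors are even in both cases. The parities of the entries of $G^b(u)$ therefore
obey every gate of $T$ and give the output the value 1. By induction on the gates,
they are the computation of $T$ on $(ab,u^{[b]})$.
\end{proof}

By Lemma~\ref{lem:univ}, $Q_T$ has degree at most $2(2e-1)\deg\psi\le d$. It has
$O(m^{3c})<M$ variables, which we identify with an initial segment of
$X_1,\dots,X_{M-1}$. Let $\widetilde Q_T(X_1,\dots,X_M)$ be the form of degree $d$
obtained by multiplying each monomial by a power of $X_M$. Thus
$\widetilde Q_T(x,u,0,\dots,0,1)=Q_T(x,u)$.

A \emph{program} is a tuple $p=(p_0,\dots,p_{k-1})$ of seeds for $(M,d)$. It defines
the form
\[
 V_p(X)=\sum_{i<k}2^i\,U_{M,d}(p_i;X).
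\]
Let $T_{j,p}$ be the $j$-test that evaluates $V_p(x_1,\dots,x_j,u,0,\dots,0,1)$
modulo $2^k$, following the definition of $U_{M,d}$, and accepts if the value is
zero. We check that it fits in $\ell$ nodes. It performs $O(kd^2M^{3c})$ ring
operations, each with $O(k^2)$ gates. Since $k\le m^{c+1}$, the number of nodes is
\begin{equation}\label{eq:size}
 \lambda+O(k^3d^2M^{3c})=O(m^{12c^2+3c+3}\log^4m)=o(\ell).
\end{equation}
We add idle gates to make it exactly $\ell$. The bound \eqref{eq:size} does not
depend on $p$, and this is what keeps the tests from growing.

\begin{definition}\label{def:cref}
Let $F$ be a CNF of size at most $m$ in variables $x_1,\dots,x_n$, where
$1\le n\le m$. Let $T_n$ be the $n$-test that ignores its label, evaluates $F$, and
accepts if $F$ is false. A \emph{compressed refutation} of $F$ consists of programs
$p^1,\dots,p^n$ and a label $u^*$ such that, with $T_{j-1}=T_{j-1,p^j}$ for
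$j\in[n]$,
\begin{enumerate}[(C1)]
\item\label{c:id} $V_{p^j}\equiv\widetilde Q_{T_j}\pmod{2^k}$, coefficient by
coefficient, for each $j\in[n]$;
\item\label{c:root} $T_0(u^*)=1$.
\end{enumerate}
\end{definition}

A polynomial of degree at most $d$ in $M$ variables has at most $(M+1)^d\le L^2$
coefficients, and all integers above have $L^{O(1)}$ bits. So \ref{c:id} and
\ref{c:root} can be checked in time $L^{O(1)}$ by expanding the polynomials. Let
$\CREF^F_m$ be the CNF, in fresh variables, of the circuit that performs this check.

\paragraph{Formalization.} We will argue about these objects in $S^1_2$.
Polynomials are given by full coefficient lists, and a string of length $L$ is part
of the input, so all the constructions take polynomial time. The numerical
inequalities for which $m$ must be large are included among the assumptions of the
formalized statements. After translation they are true sentences, which $\EF$
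verifies by evaluation. Besides integer arithmetic, the arguments use only the
bounds of Lemma~\ref{lem:univ}, the fact that evaluation of coefficient lists
commutes with sums, products and reduction modulo $2^k$, and the correctness of the
school circuits for addition and multiplication. Each of these is proved by
induction on a polynomial-time predicate along a list or a circuit. The same is
true of Lemma~\ref{lem:Q}. So all of them are available in $S^1_2$.

\section{The Upper Bounds}

We first show that $\EF$ proves the reflection principle for compressed
refutations. In this section and the next, $F$ and $n$ are as in
Definition~\ref{def:cref} unless stated otherwise.

\begin{theorem}\label{thm:ub}
The CNF $F\land\CREF^F_m$ has an $\EF$ refutation of size $L^{O(1)}$.
\end{theorem}

\begin{proof}
Argue in $S^1_2$. Let a compressed refutation of $F$ and an assignment
$a\in\bits^n$ be given. Define labels by $u_0=u^*$ and $u_j=u_{j-1}^{[a_j]}$. They
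all have $\lambda$ bits, so the sequence is computable in polynomial time. We show
by induction on $j$ that
\begin{equation}\label{eq:path}
 T_j(a_1\dots a_j,u_j)=1.
\end{equation}
For $j=0$ this is \ref{c:root}. Suppose it holds for $j-1$. By the definition of
$T_{j-1}$, the form $V_{p^j}$ vanishes modulo $2^k$ at
$(a_1,\dots,a_{j-1},u_{j-1},0,\dots,0,1)$. By \ref{c:id}, so does
$\widetilde Q_{T_j}$. Thus $Q_{T_j}(a_1\dots a_{j-1},u_{j-1})\equiv0\pmod{2^k}$, and
Lemma~\ref{lem:Q}(a) gives \eqref{eq:path}.

For $j=n$, \eqref{eq:path} says that $a$ falsifies $F$. Now apply \ref{f:trans}, and
fix all inputs other than $a$ and the compressed refutation.
\end{proof}

\begin{lemma}\label{lem:toref}
There is a constant $\kappa$ such that for every $t\ge L^\kappa$, the CNF
$\CREF^F_m$ reduces to $\REF^F_t$ in size $t^{O(1)}$.
\end{lemma}

\begin{proof}
Let $\pi$ be the refutation from Theorem~\ref{thm:ub}. Given an assignment that
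satisfies $\CREF^F_m$, the circuit $\Phi$ applies the algorithm of \ref{f:restr} to
$\pi$ and this assignment. The result is an $\EF$ refutation of $F$, of size at most
$L^\kappa$ for a suitable integer $\kappa\ge1$. The circuit pads it to $t$ bits and
computes the gate variables of $\REF^F_t$. By \ref{f:restr} and \ref{f:trans}, $\EF$
proves in size $t^{O(1)}$ that $\Phi$ is correct provided $\pi$ is a refutation of
$F\land\CREF^F_m$. As $\pi$ is a fixed string, $\EF$ verifies that condition by
evaluation.
\end{proof}

\section{The Lower Bounds}

We now show that a student whose queries are all answered correctly obtains a
compressed refutation of any unsatisfiable CNF.

\begin{lemma}\label{lem:student}
If $F$ is unsatisfiable, then there is an $m$-student $\Sigma$ of degree $d$ such
that $\ANS_\Sigma$ reduces to $\CREF^F_m$ in size $(2^nL)^{O(1)}$.
\end{lemma}

\begin{proof}
The student works in two stages.

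\emph{Stage 1: the programs.} For $j=n,\dots,1$, the student knows $T_j$ and finds
$p^j$ with $k$ queries of degree $d$ in $M$ variables. It starts with
$R_0=\widetilde Q_{T_j}$. For $i=0,\dots,k-1$ it queries the form whose coefficients
are the parities of those of $R_i$. It calls the answer $p^j_i$ and puts
\[
 R_{i+1}=\bigl(R_i-U_{M,d}(p^j_i;X)\bigr)/2,
\]
rounding the coefficients down. After these $k$ queries it sets
$T_{j-1}=T_{j-1,p^j}$.

\emph{Stage 2: the labels.} The student assigns a label $u_a$ to each binary string
$a$ of length at most $n$. Strings of length $n$ get the zero label. For
$j=n,\dots,1$ and each $a\in\bits^{j-1}$, it finds the computations $z^0$ and $z^1$
of $T_j$ on $(a0,u_{a0})$ and $(a1,u_{a1})$. It queries the form of degree $e$ in $m$
variables with coefficient list $(z^0,z^1,0,\dots,0)$, and calls the answer $u_a$.
Let $u^*$ be the label of the empty string.

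There are $nk+2^n-1$ queries. Their degrees and numbers of variables are fixed in
advance, and each query is computed from the earlier answers in time
$(2^nL)^{O(1)}$. This defines $\Sigma$.

Now argue in $S^1_2$, given a string of length $2^nL$. Assume that all $2^n$
assignments falsify $F$ and that all answers are correct. In Stage 1, for either
choice of $\K$, a correct answer satisfies $U_{M,d}(p^j_i;X)\equiv R_i\pmod2$. So no
rounding occurs, and induction on $i\le k$ gives
\[
 \widetilde Q_{T_j}=\sum_{h<i}2^h\,U_{M,d}(p^j_h;X)+2^iR_i .
\]
For $i=k$ this yields \ref{c:id}.

Next we show by downward induction on $j$ that
\begin{equation}\label{eq:level}
 T_j(a,u_a)=1\quad\text{for all }a\in\bits^j.
\end{equation}
This is a polynomial-time predicate, because the input has length at least $2^n$.
For $j=n$ it is the assumption on $F$. Suppose it holds for $j\ge1$, and let
$a\in\bits^{j-1}$. The computations $z^0,z^1$ used for $a$ are accepting. Since the
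answer $u_a$ is correct, $G^b(u_a)=z^b$ in $\K$ for both $b$. By
Lemma~\ref{lem:Q}(b), $Q_{T_j}(a,u_a)\equiv0\pmod{2^k}$. By \ref{c:id}, this means
that $T_{j-1}(a,u_a)=1$. The induction is complete, and the case $j=0$ is
\ref{c:root}.

Let $\Phi$ output $p^1,\dots,p^n,u^*$ and the gate variables of $\CREF^F_m$ that they
determine. Apply \ref{f:trans} and fix all inputs other than the answers. The
assumption on $F$ becomes a true sentence of size $(2^nL)^{O(1)}$, which $\EF$
verifies by evaluation. What remains is the required reduction.
\end{proof}

Combining the two reductions, we obtain the following unconditional statement.

\begin{theorem}\label{thm:red}
Let $P$ be strong, let $F$ be an unsatisfiable CNF of size at most $m$ in $n$
variables, and let $t\ge L^\kappa$. If $\REF^F_t$ has a $P$ refutation of size $S$,
then for some $m$-student $\Sigma$ of degree $d$, the CNF $\ANS_\Sigma$ has a $P$
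refutation of size $(2^nS)^{O(1)}$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:red} first to Lemma~\ref{lem:toref} and then to
Lemma~\ref{lem:student}. The size bound follows from $L\le t\le S$.
\end{proof}

The factor $2^n$ does no harm, since $m$ can be any fixed power of the size of $F$.

\begin{theorem}\label{thm:lb}
Let $P$ be a strong proof system that satisfies $\PS_\K$. There is a
time-constructible function $t(r)\ge r$, polynomially bounded if $\K=\Z$ and
quasi-polynomially bounded if $\K=\F$, with the following property. For all large
$r$ and every unsatisfiable CNF $F$ of size at most $r$, the CNF $\REF^F_{t(r)}$ has
no $P$ refutation of size at most $2^r$.
\end{theorem}

\begin{proof}
Take $c$ and $\varepsilon\le1$ from Definition~\ref{def:ps}, with $D=160c^2$ if
$\K=\Z$. Let $m=r^{\lceil2/\varepsilon\rceil}$ and $t(r)=L^\kappa$. Suppose that
there is a refutation of size at most $2^r$. As $F$ has at most $r$ variables,
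Theorem~\ref{thm:red} gives an $m$-student $\Sigma$ of degree $d$ and a $P$
refutation of $\ANS_\Sigma$ of size $2^{O(r)}$. For large $r$ this is less than
$2^{r^2}\le2^{m^\varepsilon}$, contrary to $\PS_\K$.
\end{proof}

\section{Proofs of Theorems \ref{thm:fdp} and \ref{thm:aut}}\label{sec:proofs}

Let $c$, $\varepsilon$ and $t(r)$ be as in the proof of Theorem~\ref{thm:lb}.

\begin{proof}[Proof of Theorem \ref{thm:fdp}]
There are $2^\lambda$ labels, and at least $2^{2\ell}$ forms of degree $e$ in $m$
variables with coefficients in $\bits$. So one of these forms has no correct answer.
Let $\Sigma$ be the student whose only query is that form, and put
$A_m=\ANS_\Sigma$. This CNF is unsatisfiable, and its size $r$ satisfies
$m\le r\le m^{O(1)}$. Item (i) is an instance of the hypothesis.

Put $B_m=\REF^{A_m}_{t(r)}$. Every $\EF$ refutation is a $P$ refutation and
$t(r)<2^{m^\varepsilon}$, so $B_m$ is unsatisfiable by (i). Item (ii) follows from
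Theorem~\ref{thm:lb}, and item (iii) from \ref{f:refl}. The bounds in (i) and (ii)
exceed every fixed power of the bound in (iii), so $P$ lacks the weak feasible
disjunction property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aut}]
Map a CNF $F$ of size $r$ to $H=\REF^F_{t(r)}$.

If $F$ is satisfiable, then \ref{f:refl} and \ref{f:restr} give an $\EF$ refutation
of $H$ of size $t(r)^{O(1)}$. Hence, for a constant $C$, the size of $H$ plus the size
of its shortest $Q$ refutation is at most $t(r)^C$. If $F$ is unsatisfiable and $r$
is large, then $H$ has no $Q$ refutation of size at most $2^{\gamma r}$, for a
constant $\gamma>0$. This follows from Theorem~\ref{thm:lb}, because $P$ simulates
$Q$.

Suppose that $Q$ is automatable in time $T$. Run the automating algorithm on $H$ for
$T(t(r)^C)$ steps, and accept if it outputs a $Q$ refutation of $H$. In each case of
the theorem we have $T(t(r)^C)=2^{o(r)}$. So for large $r$ this procedure accepts
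exactly the satisfiable $F$. Its running time is polynomial in $t(r)+T(t(r)^C)$,
which is polynomial, quasi-polynomial or subexponential in $r$, as claimed.
\end{proof}

\section{Proof of Theorem \ref{thm:frege}}

The labels in the proof of Theorem~\ref{thm:ub} are defined by a deep computation,
which Frege is not known to handle. For Frege we use a tree of constant depth and
linear compression.

Fix $K\ge2$. Let $b$ be large, $m=2^b$ and $n=Kb$. All matrices are $m\times m$ over
$\F$. Splitting the two factors into square blocks, we write $\WR_m$ as
\begin{equation}\label{eq:wr}
 T_aS_a=I,\qquad T_aS_{a'}=0\qquad(a,a'\in\bits^b,\ a\ne a').
\end{equation}
These are among the relations of Leavitt's algebras \cite{Lea}. They say that a
space contains $m$ independent copies of itself.

A \emph{term} is built from matrix variables, $0$ and $I$ by binary products, sums of
at most $m$ terms, and multiplication by Boolean formulas of size at most $m$. The
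entries of a term of depth $h\ge1$ are formulas of size $m^{O(h)}$. Instances of the
ring laws for such terms have Frege proofs of size $m^{O(h)}$; see \cite{SC}. We turn
a system of matrix equations into a CNF by naming its subformulas, which changes the
size of Frege refutations only polynomially. Implicit constants in this section do
not depend on $K$.

Let $C$ be a circuit with inputs $x_1,\dots,x_n$ and at most $m$ gates. Divide the
inputs into $K$ blocks of $b$ bits, and let $\beta(i)$ be the block containing $x_i$.
If $a\in\bits^b$ is an assignment to that block, write $a[i]$ for the value of $x_i$.
The system $\MAT^C$ has matrix variables $S_a,T_a$ for $a\in\bits^b$, $E_j$ for
$j\in[K]$, $X_{i,j}$ for $i\in[n]$ and $j\le\beta(i)$, and $Y_g$ for each gate $g$.
Put $E_{K+1}=I$ and $Y_{x_i}=X_{i,1}$. The equations are, for all $a$ and $i$:
\begin{align}
 T_aS_a&=I,\label{eq:m1}\\
 E_jS_a&=S_aE_{j+1} && j\in[K],\label{eq:m2}\\
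 X_{i,j}S_a&=S_aX_{i,j+1} && j<\beta(i),\label{eq:m3}\\
 X_{i,j}S_a&=a[i]\,S_aE_{j+1} && j=\beta(i),\label{eq:m4}\\
 Y_g&=E_1+Y_hY_{h'} && \text{$g$ a gate with predecessors $h,h'$},\label{eq:m5}\\
 Y_g&=0 && \text{$g$ the output gate}.\label{eq:m6}
\end{align}
The size of $\MAT^C$ is $m^{O(1)}$.

\begin{lemma}\label{lem:fub}
The conjunction of the CNF of $C$ with $\MAT^C$ has a Frege refutation of size
$m^{O(\log K)}$.
\end{lemma}

\begin{proof}
Let $\chi_{j,a}$ be the formula saying that the $j$th block of $x$ equals $a$. Put
$S^{(j)}=\sum_a\chi_{j,a}S_a$ and $T^{(j)}=\sum_a\chi_{j,a}T_a$. For
$\beta(i)<j\le K+1$, let $X_{i,j}$ denote the term $x_iE_j$. By cases on the value of
the $j$th block, \eqref{eq:m1}--\eqref{eq:m4} give, for all $j\in[K]$ and $i\in[n]$,
\[
 T^{(j)}S^{(j)}=I,\qquad E_jS^{(j)}=S^{(j)}E_{j+1},\qquad
 X_{i,j}S^{(j)}=S^{(j)}X_{i,j+1}.
\]
Let $W=S^{(1)}\cdots S^{(K)}$, bracketed as a balanced tree, and let
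$W'=T^{(K)}\cdots T^{(1)}$, bracketed as its mirror image. These terms have depth
$O(\log K)$. From $AV=VA'$ and $A'V'=V'A''$ we get $A(VV')=(VV')A''$ in a constant
number of steps, and left inverses compose in the same way. Going up the tree we
derive
\[
 W'W=I,\qquad E_1W=W,\qquad X_{i,1}W=x_iW.
\]
Let $z_g$ be the variable for the node $g$ in the CNF of $C$. Gate by gate,
\eqref{eq:m5} gives $Y_gW=(1+z_hz_{h'})W=z_gW$. At the output gate, $z_g=1$ and
$Y_g=0$. So $W=0$, and hence $I=0$. The derivation has $m^{O(1)}$ steps, all on
terms of depth $O(\log K)$.
\end{proof}

\begin{lemma}\label{lem:flb}
If $C$ is unsatisfiable and $\MAT^C$ has a Frege refutation of size $R$, then $\WR_m$
has a Frege refutation of size $R^{O(1)}m^{O(K)}$.
\end{lemma}

\begin{proof}
For words $\alpha$ of length at most $K$ over the alphabet $\bits^b$, define terms
$\Pi_\alpha$. For the empty word take $I$, and put
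$\Pi_{a\alpha}=S_a\Pi_\alpha T_a$. From \eqref{eq:wr} we derive
\begin{equation}\label{eq:pi}
 \Pi_{a\alpha}S_a=S_a\Pi_\alpha,\qquad \Pi_{a\alpha}S_{a'}=0\quad(a\ne a').
\end{equation}
By induction on the length we also derive $\Pi_\alpha^2=\Pi_\alpha$, and
$\Pi_\alpha\Pi_{\alpha'}=0$ for distinct words of equal length.

View a word of length $K-j+1$ as an assignment to blocks $j,\dots,K$. For a word
$\alpha$ of length $K$, let $g(\alpha)$ be the value of the node $g$ on $\alpha$.
Substitute
\[
 E_j:=\sum_{|\alpha|=K-j+1}\Pi_\alpha,\qquad
 X_{i,j}:=\sum_{|\alpha|=K-j+1}\alpha(x_i)\,\Pi_\alpha,\qquad
 Y_g:=\sum_{|\alpha|=K}g(\alpha)\,\Pi_\alpha .
\]
Equation \eqref{eq:m1} is part of \eqref{eq:wr}. Equations
\eqref{eq:m2}--\eqref{eq:m4} follow from \eqref{eq:pi}. Equation \eqref{eq:m5} holds
because the $\Pi_\alpha$ are orthogonal idempotents and
$g(\alpha)=1+h(\alpha)h'(\alpha)$. Equation \eqref{eq:m6} holds because $C$ is
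unsatisfiable. These derivations have $m^{O(K)}$ steps on terms of depth $O(K)$. We
finish by applying the substitution to the given refutation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frege}]
Given a circuit, add fewer than $K$ idle inputs so that $K$ divides $n$. Suppose that
the resulting circuit $C$ has at most $m=2^{n/K}$ gates. If $C$ is satisfiable, then
restricting the refutation of Lemma~\ref{lem:fub} gives a refutation of $\MAT^C$ of
size $m^{O(\log K)}$. If $C$ is unsatisfiable, then by Lemma~\ref{lem:flb} and the
hypothesis, $\MAT^C$ requires size $m^{\omega(1)}$.

So for large $n$, a polynomial-time automating algorithm distinguishes the two cases
in time $m^{O(\log K)}=2^{O(n\log K/K)}$. Taking $K$ large and $\delta=1/K$ proves
item~1.

For item 2, let $C$ be the circuit that evaluates an unsatisfiable 3-CNF $F$. Apply
the weak feasible disjunction property to Lemma~\ref{lem:fub}. For large $n$, the
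conjunct with a refutation of size $m^{O(\log K)}$ must be the CNF of $C$. Each gate
of $C$ is defined by a formula of size $O(|F|)$. Substituting these formulas gives a
refutation of $F$ of size $2^{O(n\log K/K)}$, and $K$ was arbitrary.
\end{proof}

\section{Conclusion}

Every strong proof system is either NP-hard to automate and without the weak
feasible disjunction property, or has subexponential proofs, at infinitely many
lengths, that some student reaches a hard polynomial. We have not proved that $\EF$
is on the first side of this alternative. The hypothesis $\PS_\Z$ would fail if lower
bounds $N^c$, for all $c$ and for suitable forms of constant degree, had
subexponential $\EF$ proofs. Lower bounds for general arithmetic circuits are the
subject of the recent preprint \cite{NW}; we have not determined whether its methods
yield such proofs.

It would therefore be valuable to replace arithmetic circuits by Boolean ones in the
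hypothesis. Our proof uses low degree twice, to obtain the polynomial \eqref{eq:Q}
and to verify \ref{c:id}, and we know no Boolean substitute for either step. We also
leave open whether a plausible hypothesis gives NP-hardness for Frege in place of
Theorem~\ref{thm:frege}. Finally, our results do not rule out weak automatability,
since an automatable system that simulates $\EF$ need not be simulated by one that
satisfies the hypothesis.

\begin{thebibliography}{99}\small

\bibitem{PAP} N. Arteche, A. Atserias, S. F. de Rezende and E. Khaniki. The proof
analysis problem. In \emph{FOCS}, 2025.

\bibitem{PAP2} N. Arteche, S. F. de Rezende, E. Khaniki and K. Risse. The proof
analysis problem for constant-depth Frege. arXiv:2611.08305, 2026.

\bibitem{AM} A. Atserias and M. M\"uller. Automating resolution is NP-hard.
\emph{J. ACM} 67(5), 2020.

\bibitem{BGKMS} T. Belova, A. Golovnev, A. S. Kulikov, I. Mihajlin and D. Sharipov.
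Polynomial formulations as a barrier for reduction-based hardness proofs. In
\emph{SODA}, 2023.

\bibitem{BPR} M. L. Bonet, T. Pitassi and R. Raz. On interpolation and
automatization for Frege systems. \emph{SIAM J. Comput.} 29(6), 2000.

\bibitem{Buss} S. R. Buss. \emph{Bounded Arithmetic}. Bibliopolis, 1986.

\bibitem{CJJ} A. R. Choudhuri, A. Jain and Z. Jin. SNARGs for P from LWE. In
\emph{FOCS}, 2021.

\bibitem{CGGM} N. Chukhin, K. Gajulapalli, A. Golovnev and I. Mihajlin. A little
derandomization goes a long way: unconditional circuit lower bounds using low-degree
PIT. arXiv:2611.07972, 2026.

\bibitem{Cook} S. A. Cook. Feasibly constructive proofs and the propositional
calculus. In \emph{STOC}, 1975.

\bibitem{Gar} M. Garl\'{\i}k. Failure of feasible disjunction property for $k$-DNF
resolution and NP-hardness of automating it. In \emph{CCC}, 2024. Preprint 2020.

\bibitem{GGLST} M. Garl\'{\i}k, S. Gryaznov, J. Lu, R. Santhanam and I. Tzameret.
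Meta-mathematics of algebraic complexity. arXiv:2610.33938, 2026.

\bibitem{GGRT} M. Garl\'{\i}k, S. Gryaznov, H. Ren and I. Tzameret. The weak rank
principle: lower bounds and applications. 2026.

\bibitem{GP} J. A. Grochow and T. Pitassi. Circuit complexity, proof complexity, and
polynomial identity testing: the Ideal Proof System. \emph{J. ACM} 65(6), 2018.

\bibitem{HT} P. Hrube\v{s} and I. Tzameret. Short proofs for the determinant
identities. \emph{SIAM J. Comput.} 44(2), 2015.

\bibitem{Jer} E. Je\v{r}\'abek. Dual weak pigeonhole principle, Boolean complexity,
and derandomization. \emph{Ann. Pure Appl. Logic} 129, 2004.

\bibitem{Kha} E. Khaniki. Jump operators, interactive proofs and proof complexity
generators. In \emph{FOCS}, 2024.

\bibitem{Kra95} J. Kraj\'{\i}\v{c}ek. \emph{Bounded Arithmetic, Propositional Logic,
and Complexity Theory}. Cambridge University Press, 1995.

\bibitem{Kra04} J. Kraj\'{\i}\v{c}ek. Dual weak pigeonhole principle,
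pseudo-surjective functions, and provability of circuit lower bounds.
\emph{J. Symb. Logic} 69(1), 2004.

\bibitem{Kra26} J. Kraj\'{\i}\v{c}ek. Failure of the strong feasible disjunction
property. arXiv:2604.04830, 2026.

\bibitem{KP} J. Kraj\'{\i}\v{c}ek and P. Pudl\'ak. Some consequences of
cryptographical conjectures for $S^1_2$ and EF. \emph{Inf. Comput.} 140(1), 1998.

\bibitem{Lea} W. G. Leavitt. The module type of a ring. \emph{Trans. Amer. Math.
Soc.} 103, 1962.

\bibitem{Pap} T. Papamakarios. Depth-$d$ Frege systems are not automatable unless
P = NP. In \emph{CCC}, 2024.

\bibitem{PS} J. Pich and R. Santhanam. Why are proof complexity lower bounds hard?
In \emph{FOCS}, 2019.

\bibitem{Pud03} P. Pudl\'ak. On reducibility and symmetry of disjoint NP pairs.
\emph{Theor. Comput. Sci.} 295, 2003.

\bibitem{Raz} R. Raz. Elusive functions and lower bounds for arithmetic circuits.
\emph{Theory of Computing} 6, 2010.

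\bibitem{Rud} S. Rudich. Super-bits, demi-bits, and NP/qpoly-natural proofs. In
\emph{RANDOM}, 1997.

\bibitem{ST} R. Santhanam and I. Tzameret. Iterated lower bound formulas: a
diagonalization-based approach to proof complexity. In \emph{STOC}, 2021.

\bibitem{SC} M. Soltys and S. A. Cook. The proof complexity of linear algebra.
\emph{Ann. Pure Appl. Logic} 130, 2004.

\bibitem{Yao} A. C.-C. Yao. On ACC and threshold circuits. In \emph{FOCS}, 1990.

\bibitem{NW} General arithmetic circuit lower bounds for the Nisan--Wigderson
polynomial. Preprint, arXiv:2612.29936, 2026.

\bibitem{Ker} Kernelization lower bounds under
$\textnormal{NP}\ne\textnormal{coNP}$. Preprint, arXiv:2612.25558, 2026.

\bibitem{WPHP} Resolution lower bounds versus the weak pigeonhole principle.
Preprint, arXiv:2612.22676, 2026.

\end{thebibliography}
\end{document}
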